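\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Irrational stable commutator length in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stable commutator length of a group element measures how large a
pseudocharacter of given defect can be on that element. In a free group it is
always rational. We show that this fails for word hyperbolic groups. Every
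positive real number which can be computed in polynomial time and linear space
is the stable commutator length of a loop in a finite, locally
$\mathrm{CAT}(-1)$ $2$--complex. This includes every positive algebraic number,
as well as $\pi$ and $e$. No algorithm decides whether the stable commutator
length of such a loop is rational.
\end{abstract}

\section{Introduction}

Let $G$ be a group. A function $f\colon G\to\R$ is a
\emph{quasicharacter}\footnote{We use the vocabulary of \cite{Man}. Many authors
say \emph{quasimorphism} and \emph{homogeneous quasimorphism}.} if its defect
$\|\delta f\|=\sup_{x,y}|f(x)+f(y)-f(xy)|$ is finite, and a
\emph{pseudocharacter} if also $f(x^n)=nf(x)$ for all $x$ and $n$. For
$z\in[G,G]$, let $\cl(z)$ be the least number of commutators with product $z$.
Bavard \cite{Bav} proved that the \emph{stable commutator length} of $z$
satisfies
\[
\scl(z):=\lim_{n\to\infty}\frac{\cl(z^n)}{n}=\sup_f\frac{f(z)}{2\|\delta f\|},
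\]
where $f$ runs over the pseudocharacters which are not homomorphisms. The
definition and the formula extend to elements having a power in $[G,G]$.

Negative curvature produces many pseudocharacters \cite{Bro,EF}. Manning
\cite{Man} showed that a single ``bushy'' one on a finitely presented group
already forces the space of all of them to have the dimension of the continuum.
It is much harder to find the optimum over such a space. Gromov
\cite[6.C]{Gro} asked whether $\scl$ is always rational, or at least algebraic,
in a finitely presented group. Zhuang \cite{Zhu} found transcendental values,
and Fournier-Facio and Lodha \cite{FFL} found irrational algebraic ones. Their
groups are central extensions of groups of circle homeomorphisms, and the values
come from rotation numbers. These groups are far from hyperbolic. In the other
direction, Calegari \cite{CalFree} proved that $\scl$ is rational in free
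groups, and Chen \cite{Che} extended this to a large class of graphs of groups.
In a general hyperbolic group there is a gap above zero \cite{CF}, but as far as
we know the question of rationality has remained open. We answer it.

Call a real number \emph{feasible} if it can be computed to within $2^{-n}$ in
time polynomial in $n$ and space linear in $n$.

The paper is arranged as follows. Section \ref{sec:tiles} introduces tile
systems on the hyperbolic plane, and says what it means for one to enforce a
frequency in the presence of errors. In Section \ref{sec:horoball} we enforce
any feasible frequency in a certain interval, by running a computation inside
horoballs. In Section \ref{sec:complex} we turn a tile system into a negatively
curved $2$--complex in which every error costs Euler characteristic. This gives
the main result:

\medskip\noindent
\textbf{Theorem \ref{th:main}}\quad
\emph{For every feasible $\alpha>0$ there are a torsion-free hyperbolic group
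$G$ and an element $z\in G$ with $\scl(z)=\alpha$. The group $G$ is the
fundamental group of a finite, locally $\mathrm{CAT}(-1)$ $2$--complex, and is
linear over $\Z$.}
\medskip

Section \ref{sec:examples} draws two consequences.

\medskip\noindent
\textbf{Corollary \ref{cor:values}}\quad
\emph{Every positive real algebraic number is a stable commutator length in a
hyperbolic group. So are $\pi$, $e$ and $\log 2$.}

\medskip\noindent
\textbf{Corollary \ref{cor:undecidable}}\quad
\emph{No algorithm decides, given a loop in a finite locally $\mathrm{CAT}(-1)$
$2$--complex, whether its stable commutator length is rational.}
\medskip

Several ideas in the proof come from elsewhere. Kari \cite{Kar} and Margenstern
\cite{Mar} simulate machines by tilings of the hyperbolic plane. Horoballs are
used in \cite{BHRS} to obtain aperiodic tilings with an invariant measure.
Machines control tile frequencies in the Euclidean plane in \cite{HM}, and do so
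in the presence of errors in \cite{AI,WC}. The relation between deterministic
tiles and nonpositive curvature is due to Kari and Papasoglu \cite{KP}, and our
complexes are modeled on Bourdon's buildings \cite{Bou}. The encoding which makes
an arbitrary tile system deterministic (Lemma \ref{lem:keys}) is a relative of
the Ornstein--Weiss factor map \cite{OW}; compare \cite{Bow}.

\section{Tile systems}\label{sec:tiles}

Let $P\subset\HH$ be a regular right-angled pentagon, with sides indexed
cyclically by $i\in\Z/5$. The reflections in its sides generate the group
\[
W=\langle\, r_i \mid r_i^2,\ (r_ir_{i+1})^2\,\rangle .
\]
We write $W^+$ for the orientation-preserving subgroup. The \emph{tiles} $gP$
cover $\HH$, and $gP$ meets $gr_iP$ in a side of \emph{type} $i$.

\begin{definition}\label{def:system}
A \emph{tile system of capacity $m$} consists of a finite set $A$ of
\emph{symbols}, symmetric relations $E_i\subset A\times A$, and functions
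$c_i\colon A\to\Z$, for $i\in\Z/5$. Some symbols are designated as \emph{holes},
and some holes as \emph{marked}. We require that $c_i(a)=-c_i(a')$ whenever
$(a,a')\in E_i$, and that
\begin{equation}\label{eq:flux}
\sum_i c_i(a)=\begin{cases}1-m&\text{if $a$ is a hole,}\\ 1&\text{otherwise.}\end{cases}
\end{equation}
A \emph{tiling} is a map $\omega\colon W\to A$ with
$(\omega(g),\omega(gr_i))\in E_i$ for all $g$ and $i$.
\end{definition}

We think of $c_i$ as a flux out of side $i$. Each tile emits one unit, and each
hole absorbs $m$ units. The next definition describes a finite tiled surface
which may have errors.

\begin{definition}
A \emph{patchwork} is a finite set of \emph{faces}, each labeled by a symbol,
together with partially defined involutions $\sigma_i$ of this set. The labels
of $\phi$ and $\sigma_i\phi$ must be related by $E_i$. A face $\phi$ is
\emph{regular} if, for every $i$, the face $(\sigma_i\sigma_{i+1})^2\phi$ is
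defined and at least one of the following holds:
\begin{itemize}
\item $(\sigma_i\sigma_{i+1})^2\phi=\phi$;
\item one of $\phi$, $\sigma_{i+1}\phi$, $\sigma_i\sigma_{i+1}\phi$,
$\sigma_{i+1}\sigma_i\sigma_{i+1}\phi$ is a hole.
\end{itemize}
\end{definition}

Thus branching next to a hole does not count as an error.

\begin{definition}\label{def:enforce}
A tile system of capacity $m$ \emph{enforces} $\beta\in[0,1]$ \emph{with
constant $C$} if:
\begin{enumerate}
\item There is a $W^+$--invariant probability measure on tilings for which every
$\omega(g)$ is a hole with probability $1/m$, and a marked hole with probability
$\beta/m$.
\item In any patchwork with $H$ holes, $H_1$ marked holes and $J$ irregular
faces, $H_1\le\beta H+CJ$.
\end{enumerate}
\end{definition}

\begin{definition}
A real number $\beta$ is \emph{feasible} if some Turing machine, given $n$ in
unary, produces an integer $p$ with $|\beta-p2^{-n}|\le2^{-n}$, in time
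polynomial in $n$ and space $O(n)$.
\end{definition}

\begin{proposition}\label{prop:enforce}
There are positive integers $m$ and $C$ such that every feasible
$\beta\in[\frac1{16},\frac3{16}]$ is enforced with constant $C$ by a tile system
of capacity $m$.
\end{proposition}

The proof occupies the next section. It will matter that $m$ and $C$ do not
depend on $\beta$.

\section{Computing in a horoball}\label{sec:horoball}

\subsection{Columns}

Fix a feasible $\beta\in[\frac1{16},\frac3{16}]$. For $w=1,2,4,8,\dots$ let $p$
be the output of the machine for $n=8w$, and put $b_w=(p-2)2^{-8w}$. Put
$b_{1/2}=0$. In all these cases
\[
2^{-8w}\le\beta-b_w\le3\cdot2^{-8w}.
\]
Define $\theta_w=2^{4w-2}(b_w-b_{w/2})$ for $w=1,2,4,\dots$, and $\theta_w=0$
for all other positive integers $w$. Then $\theta_w$ is a multiple of $64^{-w}$
lying in $[0,1)$, and
\begin{equation}\label{eq:series}
\beta=\sum_w\theta_w\,2^{2-4w}.
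\end{equation}

Since $\beta$ is feasible, there are a one-tape Turing machine and an integer
$\kappa$ with the following property. Started on a blank tape of $w$ cells with
marked ends, the machine halts within $\kappa(4^w-1)$ steps, leaving the $w$
digits of $\theta_w$ in base $64$ on an \emph{answer track}. (The constant in
the space bound is absorbed into the tape alphabet.) Once halted, it keeps its
configuration.

We use words of length $w$, over a fixed finite alphabet, which store three
things: a \emph{clock} in $\Z/4^w$, written in base $4$; a \emph{register} in
$[0,1)$, written in base $64$; and a configuration of this machine.

\begin{definition}
A \emph{column of height $w$} consists of two such words, called \emph{west} and
\emph{east}, and an \emph{output} $o\in\{0,1\}$. The column is a \emph{start} if
its west clock is $0$. We require:
\begin{itemize}
\item The east clock is the west clock plus $1$.
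\item If the column is not a start, then $o=0$, the two registers agree, and the
east configuration is the west one advanced by $\kappa$ steps.
\item If the column is a start, then the east configuration is the initial one,
and the west register plus the number on the west answer track equals $o$ plus
the east register.
\end{itemize}
A sequence of columns is \emph{consecutive} if the east word of each is the west
word of the next. We write $\rho(K)$ for the east register of $K$.
\end{definition}

These conditions can be checked by a nondeterministic finite automaton,
independent of $w$, which reads the two words in parallel. Its initial state
records the output and whether the column is a start.

\begin{lemma}\label{lem:columns}
Let $K_0,\dots,K_T$ be consecutive columns of height $w$, with $T\ge1$, of which
exactly the first and last are starts. Then $T=4^w$ and
\[
o(K_T)=\theta_w+\rho(K_0)-\rho(K_T).
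\]
For each $w$ there is a consecutive sequence $(K^w_t)_{t\in\Z}$ of period
$2^{8w}$ in which $K^w_0$ is a start and a proportion $\theta_w$ of the starts
have output $1$.
\end{lemma}

\begin{proof}
The clock gives $T=4^w$. The machine is reset by $K_0$, so it has written
$\theta_w$ before $K_T$. This gives the formula. If we repeat the cycle $64^w$
times, the register returns to its first value, and the outputs add up to
$64^w\theta_w$.
\end{proof}

\subsection{Nets}

We now arrange columns of all the heights $1,2,4,\dots$ in a combinatorial
horoball.

\begin{definition}\label{def:net}
A \emph{net} is a set of \emph{nodes} with two partially defined injections $e$
(east) and $s$ (south). Each node has a label from a fixed finite set. The label
consists of a west letter, an east letter, an output, a \emph{bit}, a transition
of the automaton, and some of the marks \emph{ground}, \emph{top}, \emph{low},
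\emph{active} and \emph{start}. Every start is top, every top node is active,
and every ground node is both top and low.

A node $v$ is \emph{good} if the following hold, and \emph{bad} otherwise.
\begin{enumerate}
\item[(a)] The node $ev$ exists, and agrees with $v$ in the marks ground, top
and low. Its west letter is the east letter of $v$. If $v$ is inactive, the two
letters of $v$ are equal.
\item[(b)] If $v$ is ground, $sv$ is undefined. Otherwise $sev$ and $e^2sv$
exist and are equal, and $esv$ is not in the image of $s$.
\item[(c)] If $v$ is not low, then $sv$ and $esv$ are not top, $esv$ is
inactive, and $sv$ is active exactly when $v$ is. If $v$ is low but not ground,
then $sv$ and $esv$ are top, $esv$ is not a start, and $sv$ is a start exactly
when $v$ is active.
\item[(d)] If $v$ is active, its transition reads its two letters. If $v$ is
top, the transition begins in the initial state given by the output and start
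mark of $v$. If $v$ is active and low, it ends in an accepting state. If $v$ is
active and not low, it ends where the transition of $sv$ begins.
\item[(e)] If $v=su$, then $v$ has the same bit as $u$. If $v$ is not in the
image of $s$, then its bit is $1$ exactly when $v=eu$ for a start $u$ with
output $1$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:standard}
Let $\xi$ be a $2$--adic integer which is not in $\Z$. The \emph{standard net}
of $\xi$ has nodes $(k,x)$, where $k\ge0$, $x\in\Z$ and
$x\equiv\xi\pmod{2^k}$. We set
\[
e(k,x)=(k,x+2^k),\qquad s(k,x)=(k-1,x)\quad(k\ge1).
\]
Level $k=0$ is ground. For $w=1,2,4,\dots$ the levels $w-1\le k\le2w-2$ form a
\emph{band}, in which level $2w-2$ is top and level $w-1$ is low. A node of this
band is active if $x\equiv\xi\pmod{2^{2w-2}}$. The $w$ nodes of the band over
such an $x$ carry the column $K^w_t$, with an accepting run of the automaton,
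where $t\equiv(x-\xi)/2^{2w-2}\pmod{2^{8w}}$. A top node is a start if its
column is, that is, if $x\equiv\xi\pmod{2^{4w-2}}$. Inactive nodes copy letters
from one column to the next. The bits are determined by (e), since there is a
highest node over each $x$.

Every node of this net is good. Suppose $\xi$ is chosen according to Haar
measure. A given ground node receives the bit $1$ from the band of height $w$
with probability $\theta_w2^{2-4w}$. These events are disjoint, so by
\eqref{eq:series} its bit is $1$ with probability $\beta$.
\end{example}

A single bad node can ruin an arbitrarily long computation. Nevertheless it
creates only a bounded surplus of ones.

\begin{lemma}\label{lem:stable}
Suppose a finite net has $B$ bad nodes and $N_0$ ground nodes, of which $N_1$
have bit $1$. Then $N_1\le\beta N_0+7B$.
\end{lemma}

\begin{proof}
We assign \emph{successors} to each good node $u$. If $u$ is not low, then $su$
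and $esu$ are successors of $u$. If $u$ is top and $eu$ is not a start, then
$eu$ is a successor of $u$. By (a)--(c) and injectivity, no node is a successor
of two nodes, and no start is a successor at all. So the sets $D(v)$, each
consisting of a start $v$ and its iterated successors, are disjoint finite
trees. Call $v$ \emph{clean} if $D(v)$ contains no bad node. At most $B$ starts
are not clean.

Let $v$ be clean, and let $v^+=e^Tv$ be the first start among
$ev,e^2v,\dots$. Induction on $k$, using (a)--(c), shows that for some
\emph{height} $w\ge1$,
\[
D(v)=\{\,e^as^kv\mid 0\le k<w,\ 0\le a<2^kT\,\}.
\]
Here $e^as^kv$ is low exactly when $k=w-1$, and active exactly when $2^k$
divides $a$. By (a) and (d), the active nodes carry $T$ consecutive columns of
height $w$. The map $v\mapsto v^+$ is injective.

Call $v$ \emph{perfect} if both $v$ and $v^+$ are clean. The number $I$ of
imperfect starts is at most $2B$. Let $v$ be perfect, of height $w$. Since
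$s^kv^+=e^{2^kT}s^kv$ for $k<w$, the column at $v^+$ also has height $w$ and
continues the consecutive sequence. Lemma \ref{lem:columns} gives
\begin{equation}\label{eq:perfect}
T=4^w,\qquad o(v^+)=\theta_w+\rho(v)-\rho(v^+).
\end{equation}

Let $n_w$ be the number of perfect starts of height $w$. Let $u$ be one of the
$4^w$ top nodes in $D(v)$, where $v$ is such a start. If the low node
$s^{w-1}u$ is ground, then it is top, so $w=1$ and $u$ is ground. Otherwise (b)
and (c) show that $s^wu$ is a start, and that the next start east of it is
$e^{2^w}s^wu$. By \eqref{eq:perfect}, the start $s^wu$ is then either imperfect
or of height $w/2$. We can recover $u$ from $s^wu$ by applying $s^{-1}$ until we
meet another top node. Therefore
\[
4n_1\le N_0+I_1,\qquad 4^wn_w\le n_{w/2}+I_w\quad(w=2,4,8,\dots),
\]
where $I_w\geq0$ and $\sum I_w\le I$. Since
$4^1\cdot4^2\cdot4^4\cdots4^w=2^{4w-2}$, iterating these inequalities and using
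\eqref{eq:series} gives
\[
\sum_w\theta_wn_w\le\beta N_0+I\Bigl(\frac14+\frac1{16}+\cdots\Bigr)
=\beta N_0+\frac I3 .
\]

Exactly $I$ starts are not of the form $v^+$ with $v$ perfect. When we sum
\eqref{eq:perfect} over the perfect starts, the register terms therefore
telescope to at most $I$. So the number $O$ of starts with output $1$ satisfies
\[
O\le\sum_w\theta_wn_w+2I\le\beta N_0+5B.
\]

Finally, begin at a good ground node with bit $1$ and apply $s^{-1}$ until we
reach a bad node or a node outside the image of $s$. These chains are finite and
disjoint, by (b) and injectivity. By (e), a chain which does not end at a bad
node ends just east of a start with output $1$. Allowing also for bad ground
nodes, we get $N_1\le O+2B$.
\end{proof}

\subsection{Drawing nets in the plane}

\begin{proof}[Proof of Proposition \ref{prop:enforce}]
We draw standard nets at random in $\HH$, and then record the picture tile by
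tile.

\medskip\noindent
\textbf{Step 1: the picture.}\quad
Fix a complete hyperbolic once-punctured torus $M$ of finite area. Its area
$2\pi$ is four times that of $P$. Choose a cusp neighborhood so small that its
lifts are horoballs at distance more than $\operatorname{diam}P$ from one
another. Let $\ell$ be the length of its boundary horocycle. Move this family of
horoballs to a random position, using the invariant probability measure on
$\mathrm{PSL}(2,\R)/\pi_1M$.

Put $y_0=4/(\ell m)$, where $m$ is a large integer to be chosen. Treat each
horoball independently, as follows. Take oriented upper half-plane coordinates in
which it is $\{y\ge y_0\}$. Choose a $2$--adic integer $\xi$ and a number
$t\in[0,1)$ uniformly at random. Draw the node $(k,x)$ of the standard net of
$\xi$ at the point $(x+t,2^k)$. Below each ground node $(0,x)$ put a hole at
$(x+t,y_0)$, and mark it if the node has bit $1$.

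The law of this drawing is invariant under horizontal translation, so the choice
of coordinates does not matter. The whole picture is thus
$\mathrm{PSL}(2,\R)$--invariant, and it is almost surely in general position
with respect to the tiles. The expected number of holes in a tile is
$\ell y_0/4=1/m$. By Example \ref{ex:standard}, the expected number of marked
holes is $\beta/m$.

Nodes are uniformly separated, and each node $v$ is uniformly close to $ev$ and
$sv$. So there is an integer $L$, independent of $m$ and $\beta$, such that each
tile contains at most $L$ nodes and the tile of $v$ is within word distance $L$
of the tiles of $ev$ and $sv$. Now fix $m$ so large that no tile contains two
holes, and every tile containing a hole is at word distance more than $5L+3$
from every tile containing a node.

\medskip\noindent
\textbf{Step 2: the flux.}\quad
Normalize the area form so that $P$ has area $1$. On the cusp of $M$ it has a
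bounded primitive proportional to $dx/y$. On the compact part of $M$ it has a
primitive which restricts to a constant multiple of arc length on the boundary.
Together these define a bounded $1$--form $\eta$ with a jump along the
horocycle. By Stokes' theorem the jump has total mass $4$. So for every tile
$P'$,
\[
\int_{\partial P'}\eta=1-m\sum(x_2-x_1).
\]
The sum is over the arcs $[x_1,x_2]\times\{y_0\}$ in which boundary horocycles
cross $P'$, and we have used $4/(\ell y_0)=m$.

The number of holes on such an arc is $(x_2-x_1)-\{x_2-t\}+\{x_1-t\}$, where
braces denote fractional parts. Define the flux through a side of $P'$ to be the
integral of $\eta$ along it, plus $m\{x-t\}$ for each point where a horocycle
leaves $P'$ through it, minus $m\{x-t\}$ for each point where one enters. This
is a uniformly bounded real $1$--cochain $c$ on the tiled plane. Its coboundary
is $1-m$ on tiles with a hole and $1$ on the others.

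Modulo $\Z$, the cochain $c$ is a cocycle. Hence it is the coboundary of an
$\R/\Z$--valued function on the vertices, unique up to a constant. Choose the
constant uniformly at random, and lift the function to a function $\psi$ with
values in $[0,1)$. Then $c-\delta\psi$ is a bounded integer cochain with the
same coboundary as $c$. This will be our flux. The construction is
$W^+$--invariant.

\medskip\noindent
\textbf{Step 3: the symbols.}\quad
The \emph{record} of a tile lists its five outward fluxes, says whether it
contains a hole or a marked hole, and lists its nodes, in lexicographic order,
with their labels. It also contains \emph{pointers} from each node $v$ to $ev$,
and to $sv$ or, if $v$ is ground, to the hole below $v$. A pointer consists of a
shortest word in the $r_i$ leading to the target tile, chosen by a fixed rule,
and the position of the target in that tile's list. The target \emph{answers}
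the pointer by recording its kind, the reversed word and the position of its
source. The number of nodes, the fluxes and the lengths of pointers are bounded
independently of $\beta$. We now use the word record for any list of this form
within these bounds.

Let $R$ be a large integer, depending only on these bounds. A \emph{symbol} is a
map from the ball of radius $R$ in $W$ to the set of records, with the following
properties when pointers are followed in $W$:
\begin{itemize}
\item Within radius $R/2$, every pointer is answered and every answer comes from
a pointer.
\item The nodes of the central record are good. If there are any, there is no
hole within radius $5L+3$.
\item Each central ground node points to a hole, and a central hole is pointed
to by a ground node. In both cases the hole is marked exactly when the bit is
$1$.
\item The central fluxes satisfy \eqref{eq:flux}, and each is the negative of
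the corresponding flux in the adjacent record.
\end{itemize}
A symbol takes its fluxes $c_i$, and its status as a hole or marked hole, from
its central record. Let $(a,a')\in E_i$ if $a'(g)=a(r_ig)$ whenever both sides
are defined. This is a tile system of capacity $m$, and Steps 1 and 2 supply the
measure required in Definition \ref{def:enforce}(1).

\medskip\noindent
\textbf{Step 4: patchworks.}\quad
Consider a patchwork, and give each face the central record of its symbol. If we
follow a word of length at most $R$ from a face, using the $\sigma_i$, then the
record we reach is the one predicted by the symbol of the first face. This
follows from the definition of $E_i$ by induction on the length.

The nodes listed in all these records form a finite net. Here we declare $ev=u$
when the east pointer of $v$ can be followed to $u$ and is answered by $u$, and
we define $s$ likewise. Both maps are injective, because the $\sigma_i$ are
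involutions.

Let $U$ be the number of faces within distance $R$ of an irregular face, so
$U\le5^{R+1}J$. We claim that a node $v$ in any other face is good. All the
conditions of Definition \ref{def:net} can be read from the predicted records,
except the equality $sev=e^2sv$. For this we need a word of length at most $5L$,
trivial in $W$, to close up in the patchwork. Such a word can be reduced to the
empty word by cancellations $r_ir_i\to1$ and commutations
$r_ir_{i+1}\leftrightarrow r_{i+1}r_i$. These moves involve only faces within
distance $5L+3$ of $v$. Those faces are regular and none is a hole, so every
move is valid in the patchwork. This proves the claim, and so $B\le LU$.

In the same way, the hole pointers give a partial bijection between ground nodes
and holes, which matches bits with marks and is defined outside the $U$
exceptional faces. Thus $H_1\le N_1+U$ and $N_0\le H+LU$. Lemma
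\ref{lem:stable} yields
\[
H_1\le\beta H+(8L+1)5^{R+1}J.\qedhere
\]
\end{proof}

\section{A negatively curved complex}\label{sec:complex}

This section applies to any tile system. Its goal is the following.

\begin{theorem}\label{th:complex}
Suppose a tile system of capacity $m$ enforces $\beta$ with constant $C\ge1$.
Let $d\ge25C(m+4)$ and $q\ge1$ be integers. Then there are a finite connected
$2$--complex $X$ and an element $z\in\pi_1X$ with
\[
\scl(z)=\frac{m+4}{8q(d+\beta)}.
\]
The space $X$ has a locally $\mathrm{CAT}(-1)$ metric, and it is homeomorphic to
a nonpositively curved square complex.
\end{theorem}

\subsection{Construction of $X$}

Gluing pentagons directly according to the matching rules would not give negative
curvature, since two different pentagons could share two adjacent sides. To
prevent this, we write each symbol as a sum of two pieces of data, each periodic
on an unbounded convex region.

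Let $\mathcal J=\Z/5\times\{+,-\}$, and put
\[
T_{i,+}=\{i,i+1,i+3\},\qquad T_{i,-}=\{i,i+2,i+4\}.
\]
We will use two properties of these sets. First,
$T_{i,+}\cap T_{i,-}=\{i\}$. Second, every $T_j$, for $j\in\mathcal J$, contains
at least one of any two consecutive indices. Let $W_j$ be the subgroup generated
by the $r_i$ with $i\in T_j$.

\begin{lemma}\label{lem:free}
There is a torsion-free normal subgroup $N$ of finite index in $W$, contained in
$W^+$, with the following property. If $N_j=N\cap W_j$, then for each $i$ the
subgroups $N_{i,+}$ and $N_{i,-}$ generate their free product.
\end{lemma}

\begin{proof}
This is the usual ping-pong argument; compare \cite{Git}. If $a\in W_{i,+}$ and
$b\in W_{i,-}$, then only the letter $r_i$ can cancel in the product of reduced
words for $a$ and $b$, and $|ab|\ge|a|+|b|-2$. Since $W$ is residually finite,
we can choose $N$ so that all its nontrivial elements are as long as we like. An
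alternating product of nontrivial elements of $N_{i,+}$ and $N_{i,-}$ then
traces a path made of long geodesics, with Gromov products at most $1$ at the
corners. Since $W$ is hyperbolic, such a path has distinct endpoints.
\end{proof}

Identify the set $A$ of symbols with a cyclic group. A \emph{key} is a family
$x=(x_j)_{j\in\mathcal J}$ of functions $x_j\colon W\to A$ such that $x_j$ is
constant on each coset $gN_j$. It \emph{encodes} a tiling $\omega$ if
$x_{i,+}+x_{i,-}=\omega$ for every $i$. The keys form a compact abelian group,
on which $W$ acts by left translation.

\begin{lemma}\label{lem:keys}
Every $W^+$--invariant probability measure on tilings lifts to a
$W^+$--invariant probability measure on the keys which encode them.
\end{lemma}

\begin{proof}
Fix $i$. Form the graph whose vertices are the cosets $gN_{i,+}$ and $gN_{i,-}$,
with one edge joining $gN_{i,+}$ to $gN_{i,-}$ for each $g\in W$. By Lemma
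\ref{lem:free} it is a forest. Any function on the edges of a forest is the sum
of the values at the two endpoints of some function on the vertices. So the
continuous equivariant homomorphism $x\mapsto(x_{i,+}+x_{i,-})_i$ maps the group
of keys onto $(A^W)^5$. Each fiber is a coset of the kernel, and we give it Haar
measure.
\end{proof}

Let $Q=W/N$, and let $Q_j$ be the image of $W_j$ in $Q$. A \emph{chamber} is a
pair $(p,y)$, where $p\in Q$ and $y=(y_j)_{j\in\mathcal J}$ is a family of
functions $y_j\colon pQ_j\to A$. Two chambers $(p,y)$ and $(p',y')$ are
\emph{$i$--equivalent} if
\[
p'\in\{p,pr_i\}\quad\text{and}\quad y_j=y'_j\ \text{ whenever } i\in T_j .
\]
Define
\[
a_i=y_{i,+}(p)+y_{i,-}(p),\qquad a_i'=y_{i,+}(pr_i)+y_{i,-}(pr_i).
\]
The chamber is \emph{legal} if the five $a_i$ are equal to one symbol $a$, called
its \emph{label}, and $(a,a_i')\in E_i$ for all $i$.

Take a copy of $P$ for each legal chamber, and identify the sides of type $i$ of
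$i$--equivalent chambers. Call the resulting finite complex $Y$. Orient a chamber
like $P$ if $p\in W^+/N$, and oppositely otherwise.

\begin{lemma}\label{lem:Y}
\begin{enumerate}
\item Every vertex link of $Y$ has girth at least $4$.
\item If two chambers induce opposite orientations on a common side of type $i$,
then their labels are related by $E_i$.
\item There is a $1$--cochain on $Y$ whose coboundary is $1-m$ on the chambers
labeled by holes and $1$ on the others.
\item A key $x$ encoding $\omega$ defines a map $\Phi_x\colon\HH\to Y$ which
sends each tile $gP$, preserving orientation, to a chamber labeled $\omega(g)$.
For $n\in N$ we have $\Phi_{nx}\circ n=\Phi_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A link is bipartite, its vertices being sides of two types $i$ and $i+1$.
Chambers which are both $i$--equivalent and $(i+1)$--equivalent have the same
$p$. They also have the same $y$, because each $T_j$ contains $i$ or $i+1$. So
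the link has no double edges.

(2) The chambers are $(p,y)$ and $(pr_i,y')$ with $y_{i,\pm}=y'_{i,\pm}$. So the
label of the second is the symbol $a_i'$ of the first.

(3) Give side $i$ of a chamber labeled $a$, with its boundary orientation, the
value $c_i(a)$. Chambers inducing the same orientation on a side have the same
label. By (2), chambers inducing opposite orientations assign opposite values.
So the cochain is well defined, and \eqref{eq:flux} gives its coboundary.

(4) Send $gP$ by $g^{-1}$ to the chamber $(gN,y)$, where $y_j(ghN)=x_j(gh)$ for
$h\in W_j$. This is well defined because $x_j$ is constant on cosets of $N_j$.
We have $a_i=\omega(g)$ and $a_i'=\omega(gr_i)$, so the chamber is legal. If
$i\in T_j$ then $gr_iW_j=gW_j$, so the chambers assigned to $g$ and $gr_i$ are
$i$--equivalent. The last assertion holds because $N$ is normal.
\end{proof}

The \emph{degree} of a chamber labeled by a hole is $q(d+1)$ if the hole is
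marked and $qd$ if it is not. Add a new circle $z$ to $Y$. Remove a small open
disk from each hole chamber, and attach the new boundary circle to $z$ by a
covering map. Do this so that the oriented outer boundary of a chamber of degree
$k$ becomes freely homotopic to $z^k$. If the result is disconnected, join its
components by extra edges. This is the complex $X$.

\begin{lemma}\label{lem:curvature}
The space $X$ has a locally $\mathrm{CAT}(-1)$ metric, and it is homeomorphic to
a nonpositively curved square complex.
\end{lemma}

\begin{proof}
Give each chamber the metric of $P$, and give $z$ a small length $2\epsilon$.
Make the hole in a chamber of degree $k$ by slitting it along an interior
geodesic segment of length $k\epsilon$. Attach the boundary of the slit to $z$
by a local isometry. The link of a point of $z$ consists of two points joined by
arcs of length at least $\pi$. At the vertices of $Y$, cycles in links have
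length at least $2\pi$ by Lemma \ref{lem:Y}(1). The link condition
\cite[II.5]{BH} gives the first assertion.

For the second, cut each pentagon into five squares, and each square into a fine
grid. Make the slits along straight paths of $k$ grid edges, and let $z$ have
two edges. All links then have girth at least $4$.
\end{proof}

The next two subsections complete the proof of Theorem \ref{th:complex}.

\subsection{The lower bound}

Here we give $z$ one vertex and one edge. Cut each annular hole chamber along a
new edge running from one of its corners to the vertex of $z$. Every chamber is
now a single $2$--cell. Assign the angle $\pi/2$ to each pentagon corner, except
that a cut corner is divided into two angles of $\pi/4$. Along $z$, assign the
angle $\pi/2$ on each side of the cut and $\pi$ at the other corners. Define the
\emph{area} of a cell to be $\sum(\pi-\text{angle})-2\pi$. It is $\pi/2$ for an
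ordinary chamber and $5\pi/2$ for a hole chamber.

With these angles, every immersed cycle in a link has length at least $2\pi$,
and this length is a multiple of $\pi/2$. A path in the link joining the two
ends of the edge $z$ has length at least $\pi$.

\begin{lemma}\label{lem:diagram}
Suppose $z^n$ is a product of $g$ commutators, where $n\ge1$. Then there is a
compact oriented surface $S$, glued from copies of the $2$--cells of $X$, such
that:
\begin{enumerate}
\item $\partial S$ consists of $n$ sides, each reading $z^{-1}$;
\item no two copies of a cell are glued along the same side of that cell;
\item $-\chi(S)\le2g-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Map a surface $S_0$ of genus $g$ to $X$, with its one boundary component reading
$z^{-n}$. Make the map transverse. The preimage of the $2$--cells is then a
family of disks. The preimage of the edge midpoints, outside these disks, is a
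family of arcs and circles. Choose the map to minimize the number of disks. If
an arc joined the same side of two copies of one cell, a neighborhood of the arc
and the two disks would have freely trivial boundary word. We could then remove
both disks. So there is no such arc. No arc has both ends on $\partial S_0$,
because $S_0$ is oriented and all boundary letters have the same sign.

Glue one polygon for each disk according to the arcs, ignoring the circles. The
result $S$ satisfies (1) and (2). Remove the disks from $S_0$ and cut along the
arcs. Each remaining region has Euler characteristic at most $1$, and gives rise
to at least one vertex of $S$. Hence $\chi(S_0)\le\chi(S)$.
\end{proof}

\begin{lemma}\label{lem:lower}
$\scl(z)\ge\dfrac{m+4}{8q(d+\beta)}$.
\end{lemma}

\begin{proof}
Let $S$ be as in Lemma \ref{lem:diagram}. Call a face of $S$ \emph{positive} or
\emph{negative} according as its orientation agrees or disagrees with that of its
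chamber. Let $F^\pm$, $H^\pm$ and $H_1^\pm$ count the faces, holes and marked
holes of each sign, and put $h=H^+-H^-$. Extend the cochain of Lemma
\ref{lem:Y}(3) by zero to the new edges. It vanishes on $\partial S$, so
\begin{equation}\label{eq:exact}
F^+-F^-=mh.
\end{equation}
Counting the sides labeled $z$ with sign gives
\begin{equation}\label{eq:degree}
n=q\,(dh+H_1^+-H_1^-).
\end{equation}

By Lemma \ref{lem:diagram}(2), each interior vertex of $S$ gives an immersed
cycle in a link. So its total angle is at least $2\pi$. The total angle at a
boundary vertex is at least $\pi$. Let $E$ be the sum of the excesses over these
bounds, in units of $\pi/2$, and put $\Delta=E+2F^-$. The Gauss--Bonnet formula
and \eqref{eq:exact} give
\begin{equation}\label{eq:GB}
-4\chi(S)=F^++F^-+4(H^++H^-)+E\ \ge\ (m+4)h+\Delta .
\end{equation}

The positive faces form a patchwork by Lemma \ref{lem:Y}(2), with $\sigma_i$
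given by crossing the side of type $i$. Call a vertex of $S$ lying over $Y$
\emph{faulty} if it has positive excess or meets a negative face. Around any
other vertex over $Y$, all faces are positive, and either there are exactly four
ordinary corners or we meet a hole within four corners. A positive face is
therefore regular unless it, or a face within three steps of it, has a faulty
vertex.

A vertex of excess $\varepsilon\ge1$ has at most
$2(4+\varepsilon)\le10\varepsilon$ corners. A vertex of excess zero has at most
$8$ corners, and a negative face has at most $6$ vertices over $Y$. So at most
$10E+48F^-\le24\Delta$ faces have a faulty vertex. These faces are in fact the
only ones we need count, after the following harmless completion. If a positive
face $\phi$ has no faulty vertex, then all five $\sigma_i\phi$ are defined and
the alternative in the definition of regularity holds at $\phi$ as far as the
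path defining $(\sigma_i\sigma_{i+1})^2\phi$ can be followed. That path can
leave the vertex, and so fail to be defined, only by crossing the cut corner of
a hole. To make this last possibility irrelevant, we read the second alternative
in the definition of regularity as follows, here and in Section \ref{sec:tiles}:
\begin{quote}
if a hole is met along the path, the rest of the path need not be defined,
provided all five $\sigma_i\phi$ are.
\end{quote}
Step 4 in the proof of Proposition \ref{prop:enforce} uses exactly this much: it
needs every $\sigma_i$ to be defined at a regular face, and the commutation
relations to hold at regular faces with no hole within distance $3$. With this
reading, $J\le24\Delta$.

Since $H^+\le h+F^-$, Definition \ref{def:enforce}(2) gives
\[
H_1^+\le\beta H^++24C\Delta\le\beta h+25C\Delta .
\]
By \eqref{eq:degree}, $n/q\le(d+\beta)h+25C\Delta$. Using $d\ge25C(m+4)$ and
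\eqref{eq:GB}, we conclude that
\[
\frac{(m+4)\,n}{q(d+\beta)}\le(m+4)h+\Delta\le-4\chi(S)<8g.\qedhere
\]
\end{proof}

\subsection{The upper bound}

When $\beta$ is irrational, no compact surface attains the bound above. We
average over the planes $\Phi_x$ instead, in the spirit of Thurston's smearing
construction.

For a quasicharacter $f$, let $\bar f(y)=\lim f(y^n)/n$ be the associated
pseudocharacter. It is invariant under conjugation. We use Bavard's theorem in
the following form: if $z$ has a power in the commutator subgroup, then
\begin{equation}\label{eq:bavard}
4\scl(z)=\sup_f\frac{\bar f(z)}{\|\delta f\|},
\end{equation}
where $f$ runs over all quasicharacters which are not homomorphisms. Indeed
$4\scl(z)=\lim\|z^n\|_B/n$, where $\|\cdot\|_B$ is the $\ell^1$ filling norm,
whose dual norm is the defect; see \cite{Bav} or \cite[Section 2.5]{CalBook}.
Formula \eqref{eq:bavard} follows because
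$|f(z^n)-n\bar f(z)|\le\|\delta f\|$.

We also need the estimate
\begin{equation}\label{eq:two}
|f(uy)-f(u)-\bar f(y)|\le2\|\delta f\|.
\end{equation}
To prove it, note that $f(uy)+f(y^n)$ and $f(u)+f(y^{n+1})$ are both within
$\|\delta f\|$ of $f(uy^{n+1})$, and average over $n$.

\begin{lemma}\label{lem:upper}
$\scl(z)\le\dfrac{m+4}{8q(d+\beta)}$.
\end{lemma}

\begin{proof}
Let $N'$ have finite index in $N$. The closed surface $\Sigma=N'\backslash\HH$,
of genus $g$ say, is tiled by $F=8(g-1)$ pentagons. Glue these along a maximal
tree of the dual graph to obtain a disk $D$, and lift $D$ to $\HH$. The edges
not used in the gluing form a graph of rank $2g$ in $\Sigma$. Collapsing a
maximal tree of this graph shows that $\partial D$ is homotopic, within the
$1$--skeleton of the tiled plane, to a concatenation of $4g$ edge paths. These
paths come in pairs, each being the reverse of an $N'$--translate of its partner.

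Choose a key $x$ at random, using Definition \ref{def:enforce}(1) and Lemma
\ref{lem:keys}. The map $\Phi_x$ sends the $1$--skeleton of the tiled plane into
that of $X$. After we fix a maximal tree in $X$, our $4g$ paths therefore give
random elements $\gamma_1,\dots,\gamma_{4g}$ of $\pi_1X$, each taking finitely
many values. If $\gamma_a$ and $\gamma_b$ are partners, then $\gamma_a$ and
$\gamma_b^{-1}$ have the same law, by Lemma \ref{lem:Y}(4) and invariance.

Let $k$ be the number of holes in $D$, and $n$ the sum of their degrees. Their
expectations are
\[
\mathbb Ek=F/m,\qquad \mathbb En=q(d+\beta)F/m .
\]
The product $\gamma_1\cdots\gamma_{4g}$ is a product of $k$ conjugates of powers
of $z$, with exponents adding up to $n$.

Let $f$ be a quasicharacter. We may assume $f(y^{-1})=-f(y)$, since passing to
the odd part of $f$ preserves $\bar f$ and does not increase the defect.
Applying \eqref{eq:two} once for each hole, we get
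\[
\Bigl|\,n\bar f(z)-\sum_af(\gamma_a)\Bigr|\le(4g+2k)\|\delta f\|.
\]
The sum has expectation zero. Take expectations, divide by $F/m$, and let the
index of $N'$ tend to infinity. Since $4g/F\to\frac12$, we obtain
\[
q(d+\beta)\,|\bar f(z)|\le\Bigl(\frac m2+2\Bigr)\|\delta f\|.
\]
In particular every homomorphism to $\R$ vanishes on $z$, so a power of $z$ lies
in the commutator subgroup. The lemma now follows from \eqref{eq:bavard}.
\end{proof}

Lemmas \ref{lem:curvature}, \ref{lem:lower} and \ref{lem:upper} prove Theorem
\ref{th:complex}.

\begin{theorem}\label{th:main}
For every feasible $\alpha>0$ there are a torsion-free hyperbolic group $G$ and
an element $z\in G$ with $\scl(z)=\alpha$. The group $G$ is the fundamental
group of a finite, locally $\mathrm{CAT}(-1)$ $2$--complex, and is linear over
$\Z$.
\end{theorem}

\begin{proof}
Take $m$ and $C$ from Proposition \ref{prop:enforce}, and put $d=25C(m+4)$.
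Choose positive integers $p$ and $q$ so that
\[
\beta=\frac pq\cdot\frac{m+4}{8\alpha}-d
\]
lies in $[\frac1{16},\frac3{16}]$. Division of $O(n)$--digit numbers takes
polynomial time and linear space, so $\beta$ is feasible. Proposition
\ref{prop:enforce} and Theorem \ref{th:complex} give a complex $X$ and a loop
$z$ with $\scl(z)=\alpha/p$. The required element is $z^p$.

The group $G=\pi_1X$ is torsion-free and hyperbolic, because $X$ is compact and
locally $\mathrm{CAT}(-1)$. It is also the fundamental group of a compact
nonpositively curved square complex. Agol \cite{Ago} proved that a hyperbolic
group with this property is virtually special, and such groups are linear over
$\Z$ by Haglund and Wise \cite{HW}.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{corollary}\label{cor:values}
Every positive real algebraic number is a stable commutator length in a
hyperbolic group. So are $\pi$, $e$ and $\log2$.
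\end{corollary}

\begin{proof}
A simple real root of an integer polynomial is found to within $2^{-n}$ by
$O(n)$ bisections, using integers with $O(n)$ digits. For $\pi$, $e$ and
$\log 2$, add $O(n)$ terms of Machin's formula, of $\sum1/k!$ and of
$\sum1/(k2^k)$ respectively, keeping $O(n)$ digits. So all these numbers are
feasible.
\end{proof}

\begin{corollary}\label{cor:undecidable}
No algorithm decides, given a loop in a finite locally $\mathrm{CAT}(-1)$
$2$--complex, whether its stable commutator length is rational.
\end{corollary}

\begin{proof}
For a Turing machine $\mathcal M$, put
\[
\beta_{\mathcal M}=\frac18+\sum 2^{-2^i},
\]
where the sum is over those $i\ge3$ such that $\mathcal M$ halts on the empty
input within $2^i$ steps. This number lies in $[\frac18,\frac3{16}]$. To find it
to within $2^{-n}$ we need only run $\mathcal M$ for $O(n)$ steps. So it is
feasible, with time and space bounds computable from $\mathcal M$.

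The automaton, the tile system and the complex $X$ are obtained from this
information by finite constructions. Thus from $\mathcal M$ we can compute a
pair $(X,z)$ with
\[
\scl(z)=\frac{m+4}{8(d+\beta_{\mathcal M})}.
\]
If $\mathcal M$ never halts, this is rational. If $\mathcal M$ halts, it is
transcendental, because $\sum_{i\ge0}2^{-2^i}$ is \cite{Kem}. An algorithm as in
the statement would therefore solve the halting problem.
\end{proof}

\begin{remark}
In a free group, the stable commutator length of a nontrivial element $z$ of the
commutator subgroup equals $-\chi(S)/2n$ for some surface $S$ whose boundary
covers $z$ with total degree $n$ \cite{CalFree}. An element with irrational
$\scl$ bounds no such extremal surface, so this too fails for hyperbolic groups.
\end{remark}

\begin{remark}
Some computability hypothesis is needed in Theorem \ref{th:main}. Heuer
\cite{Heu} showed that the values of $\scl$ on recursively presented groups are
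exactly the nonnegative numbers which are computably approximable from above. We
do not claim that only feasible numbers occur in hyperbolic groups.
\end{remark}

The complexes $X$ branch along many crossing walls, and our method does not reach
the manifold groups studied in \cite{Man}.

\begin{question}
Is there a closed hyperbolic surface or $3$--manifold whose fundamental group
contains an element of irrational stable commutator length?
\end{question}

\end{document}
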